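\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\CV}{\mathcal V}
\newcommand{\CE}{\mathcal E}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\CG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\vs}{\varsigma}

\title[Hyperbolic extensions with free kernel]{Every cubulated hyperbolic group has a hyperbolic extension with free kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a hyperbolic group $G$ acting geometrically on a CAT(0) cube complex, we construct an action of $G$ on a finitely generated nonabelian free group $F$ for which $F\rtimes G$ is hyperbolic. In particular, the quotient of a hyperbolic group by a finitely generated nonabelian free normal subgroup can be any closed hyperbolic $3$--manifold group, and can have arbitrarily large cohomological dimension. The extension acts on a bundle of trees over the cube complex. We prove that this bundle is hyperbolic using preferred paths modeled on those of Dowdall, Durham, Leininger and Sisto for extensions of Veech groups.
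\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of finite rank at least $2$, and consider an extension
\[ 1\to F\to \Gamma\to G\to 1 .\]
If $\Gamma$ is hyperbolic, then so is $G$ \cite{Mos96}, and the monodromy $G\to\Out(F)$ has finite kernel. A basic problem is to decide which hyperbolic groups $G$ occur in this way. If the kernel is only required to be finitely generated, then every finitely presented group occurs, by the construction of Rips \cite{Rips}. A hyperbolic kernel is much harder to arrange.

For $G=\mathbb Z$, the extension is hyperbolic exactly when the monodromy is atoroidal, by Bestvina--Feighn \cite{BF} and Brinkmann \cite{Bri}. Bestvina--Feighn--Handel \cite{BFH} found examples with $G$ free of rank two. Dowdall--Taylor \cite{DT} gave a general sufficient condition for hyperbolicity and used it to produce virtually free quotients with torsion. There is a parallel theory for surface group kernels \cite{Mos97,FM}. In all of these examples $G$ is virtually free. In the 1990s, Mosher and Mj asked whether a hyperbolic extension of a nonelementary hyperbolic group can have a quotient of any other kind; see \cite[\S1.1]{KL} for the history. The closest results that we know of in the literature concern surface kernels and surface quotients. Kent--Leininger \cite{KL} constructed atoroidal extensions of this type, which they conjecture to be hyperbolic, and Dowdall--Durham--Leininger--Russell--Sisto \cite{DDLRS} constructed hierarchically hyperbolic ones.

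We show that quotients exist in abundance, and in all dimensions. Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem}\label{T:main}
Let $G$ be a cubulated hyperbolic group. Then $G$ acts on a finitely generated nonabelian free group $F$ so that $F\rtimes G$ is hyperbolic and $G\to\Out(F)$ is injective.
\end{theorem}

The theorem applies to finitely presented $C'(1/6)$ groups \cite{Wise} and to hyperbolic right-angled Coxeter groups. It also applies to closed hyperbolic $3$--manifold groups and to the uniform arithmetic real hyperbolic lattices of simplest type \cite{KM,BW}. This gives the following.

\begin{corollary}
For every $d\ge2$ there is a closed hyperbolic $d$--manifold $M$ and a hyperbolic group of the form $F\rtimes\pi_1M$. For $d\le 3$, every closed hyperbolic $d$--manifold has this property.
\end{corollary}

Our approach comes from the work of Dowdall--Durham--Leininger--Sisto \cite{DDLS} on extensions of lattice Veech groups. In their bundle, the cone points of the flat fibers sweep out horizontal copies of the base. A saddle connection joins two of these copies and is short over a horoball. Their \emph{preferred paths} run horizontally and cross each saddle connection where it is short. Hyperbolicity of a collapsed bundle is then proved by analyzing single Euclidean triangles, then fans of them, and finally general triangles.

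We build a bundle of trees with the same features over a cube complex. Vertices replace cone points, edges replace saddle connections, and convex regions replace horoballs. The Euclidean triangles are replaced by finite graphs of large girth, which we call blocks. Two differences matter. First, there is no flat structure to supply the bundle, so it must be constructed by hand. Second, the construction can be made so that no product regions occur, and nothing has to be collapsed. The rank of $F$ is very large, and we make no claim about surface group kernels.

\subsection{Outline and proofs}
Background is collected in \S\ref{S:background}. In \S\ref{S:setup} we define \emph{sliding systems}. These are families of finite graphs, indexed by the vertices of the cube complex, in which ends of edges slide along paths whenever a wall is crossed. We isolate three conditions on such a system and reduce Theorem~\ref{T:main} to two statements about them.

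The first, proved in \S\ref{S:hyperbolicity}, is that the conditions force the bundle to be hyperbolic. It is related in spirit to the combination theorems of \cite{BF,MjS,Martin}, but we prove it directly, following the scheme of \cite{DDLS}.

The second is that the conditions can be met. The difficulty is that every cycle of the fiber must be broken along every long geodesic of the base, while a path used for sliding must stay intact along an entire wall. We use two kinds of edges. Edges of the first kind move according to parities of wall crossings, and they break the short cycles. Edges of the second kind move according to a sparse random rule, and they break the long cycles. The rules are prepared in \S\ref{S:rules} using separability, and the graphs are assembled in \S\ref{S:construction}. Recurring notation is listed in Appendix~\ref{S:notation}.

\section{Definitions and background}\label{S:background}

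\subsection{Hyperbolicity}
We use the following criterion of Masur--Schleimer \cite{MS}, in the form given by Bowditch \cite[Proposition 3.1]{Bow}.

\begin{proposition}[Guessing geodesics]\label{P:guess}
Suppose each pair of vertices $x,y$ of a connected graph is assigned a connected subgraph $L(x,y)$ containing them. Suppose there is a constant $h$ such that $L(x,y)$ always lies in the $h$--neighborhood of $L(x,z)\cup L(z,y)$, and has diameter at most $h$ when $d(x,y)\le1$. Then the graph is hyperbolic.
\end{proposition}

\subsection{Cube complexes}
Fix an infinite hyperbolic group $G$ acting properly and cocompactly on a CAT(0) cube complex $X$. We regard $X$ as its vertex set with the edge path metric, which is $\delta$--hyperbolic. Hyperplanes are called \emph{walls}. The \emph{carrier} of a wall $H$ is the set of endpoints of its dual edges. It is convex, and $H$ divides it into two \emph{sides}. When we measure distance to a wall, project to it, or separate it from something, we mean its carrier. After passing to the essential core \cite{CS}, we may assume that every wall has vertices arbitrarily far from it.

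We use the following standard facts.
\begin{enumerate}[(C1)]
\item A convex set $U$ has a $1$--Lipschitz nearest point projection $\pi_U$. For $q\in U$, the point $\pi_Up$ lies on a geodesic from $p$ to $q$. A wall separates $p$ from $\pi_Up$ if and only if it separates $p$ from $U$.
\item Each wall crossed by a shortest path between two convex sets separates them.
\item Suppose two geodesics cross the same walls in the same order and direction. Then they are joined by a sequence of such geodesics in which consecutive terms lie in the two sides of a wall.
\end{enumerate}

\begin{lemma}\label{L:constants}
There are integers $\rho'>\rho\ge1$ and a function $c(\cdot)$ with $c(\rho)<\rho'$ such that:
\begin{enumerate}
\item If $A,A'$ are convex and $d(A,A')\ge\rho'$, then some ball of radius $\rho/2$ meets every convex set that is at distance at most $\rho$ from both $A$ and $A'$.
\item For any vertex $p$ and wall $H$, at most $c(r)$ walls within distance $r$ of $H$ separate $p$ from $H$.
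\end{enumerate}
\end{lemma}
\begin{proof}
Take $\rho\ge8\delta+2$. In (1), center the ball at a vertex nearest the midpoint of a shortest path from $A$ to $A'$. Thinness of geodesic hexagons gives the claim for all large $\rho'$. In (2), let $W$ separate $p$ from $H$. By (C1), a wall separating $\pi_Hp$ from $W$ separates $H$ from $W$. Hence $d(\pi_Hp,W)=d(H,W)$, and the claim follows from bounded valence.
\end{proof}

Two sets are \emph{near} each other if their distance is at most $\rho$.

\subsection{Separability}
The next statement combines theorems of Agol \cite{Agol}, Haglund--Wise \cite{HW} and Minasyan \cite{Min06}.

\begin{theorem}\label{T:separable}
The group $G$ is virtually torsion free. If $P_1,\dots,P_k<G$ are quasiconvex and $g_i\in G$, then $g_0P_1g_1\cdots P_kg_k$ is closed in the profinite topology.
\end{theorem}

Thus, given finitely many such sets, some finite index normal subgroup misses all of those that do not contain $1$.

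\subsection{Diagrams and the local lemma}
An \emph{arc} of a disk diagram is a maximal path whose internal vertices have valence two. A \emph{spur} is a vertex of valence one. A \emph{shell} is a face whose boundary consists of a subpath of the boundary of the diagram, its \emph{outer path}, and at most three interior arcs. A \emph{ladder} is a diagram that is a linearly ordered union of at least two faces and isolated edges, in which only consecutive terms meet.

\begin{theorem}[{\cite[Theorem 9.4]{MW}}]\label{T:ladder}
Suppose every interior face of a disk diagram has at least six arcs. Then the diagram is a point, a single face, or a ladder with a spur or shell at each end, or else it has at least three spurs and shells in total.
\end{theorem}

We also need the Lov\'asz local lemma \cite[Chapter 5]{AS}. Suppose finitely many events are determined by independent random variables. Suppose each has probability at most $p$ and shares variables with at most $d$ of the events, itself included. If $3pd\le1$, then with positive probability none of them occurs.

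\section{Setup and notation}\label{S:setup}

\subsection{Sliding systems}
Let $N<G$ have finite index, and let $V$ and $\CE$ be finite sets. Suppose each $e\in\CE$ has a \emph{tail} in $V$ and an $N$--invariant \emph{head function} $h_e\colon X\to V$. Each $b\in X$ then determines a graph $Y_b$ with vertex set $V$ and edge set $\CE$, in which $e$ runs from its tail to $h_e(b)$. We say that $e$ is \emph{still} at a wall $H$ if $h_e$ is constant on the carrier of $H$. It \emph{moves} at $H$ if $h_e$ is constant on each side of $H$, with two different values.

\begin{definition}
These data form a \emph{sliding system} if the following hold.
\begin{enumerate}
\item If $h_e$ differs at the ends of an edge dual to $H$, then $e$ moves at $H$.
\item For each wall $H$, the edges that move at $H$ are partitioned into sets $M$, each equipped with an embedded path $S$ of edges that are still at $H$. The path $S$ contains both heads of each edge in $M$. The tails of the edges in $M$ are distinct and do not lie on $S$.
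\end{enumerate}
We call $(M,S)$ a \emph{move} at $H$, with \emph{spine} $S$. The moves are required to depend only on the $N$--orbit of $H$.
\end{definition}

The walls at which $e$ moves cut $X$ into convex sets, the \emph{regions} of $e$. For a geodesic $\ell$ in $X$, let $Y_\ell$ be the graph on $V$ formed by the edges that have a region containing $\ell$. It is a subgraph of $Y_b$ for every $b\in\ell$.

\subsection{The bundle}
Let $b,b'$ be the ends of an edge dual to $H$. Define an isomorphism $f_{b'b}$ from the fundamental groupoid of $Y_b$ to that of $Y_{b'}$ as follows. It fixes all vertices and all edges that do not move at $H$. For a move $(M,S)$, it sends $e\in M$ to $e$ followed by the path in $S$ from $h_e(b')$ to $h_e(b)$. Its inverse is $f_{bb'}$.

If $H'$ crosses $H$, then no edge of $M\cup S$ moves at $H'$. So these isomorphisms commute around every square of $X$. Since $X$ is simply connected, composing them gives well defined isomorphisms $f_{b'b}$ for all $b,b'\in X$. They satisfy $f_{gb',gb}=f_{b'b}$ for $g\in N$.

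Fix $b_0\in X$ and $v_0\in V$, and let $F=\pi_1(Y_{b_0},v_0)$. Since $Y_{gb_0}=Y_{b_0}$, the maps $\phi_g=f_{b_0,gb_0}$ define an action of $N$ on the groupoid of $Y_{b_0}$, and hence on $F$. Let $\CV$ be the set of morphisms of this groupoid that start at $v_0$. Using $f_{bb_0}$, we view the universal cover of the component of $v_0$ in $Y_b$ as a tree $T_b$ with vertex set $\CV$.

Let $E$ be the graph with vertex set $\CV\times X$, with \emph{horizontal} edges given by a copy of the $1$--skeleton of $X$ in each $\{v\}\times X$, and \emph{vertical} edges given by a copy of $T_b$ in each $\CV\times\{b\}$. It is connected and locally finite. The formula $(a,g)(v,b)=(a\,\phi_g(v),gb)$ defines a proper cocompact action of $F\rtimes N$ on $E$.

\subsection{Connections and blocks}
Let $v\in\CV$ lie over the tail of $e$. The far end of the lift of $e$ to $T_b$ starting at $v$ is constant as $b$ ranges over a region $U$ of $e$. We call $(v,e,U)$ a \emph{connection} with region $U$. Let $\CZ$ be the graph with vertex set $\CV$ whose edges are the connections. Every $T_b$ is a spanning tree of $\CZ$.

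Let $(M,S)$ be a move at $H$. On either side of $H$ the graph $S\cup M$ is a tree. Consider the graph consisting of $S$ and both versions of each edge of $M$, one from each side. By the definition of $f_{b'b}$, it lifts to a family of disjoint copies of itself in $\CZ$. These copies are the \emph{blocks} of the move, and $H$ is their \emph{wall}. A block has at most $|V|$ vertices. The region of each of its connections contains a side of $H$.

\subsection{Tight systems}

\begin{definition}
A sliding system is \emph{tight} if there are positive integers $\lambda,R$ such that:
\begin{enumerate}[(T1)]
\item Every block has girth at least $20\lambda$, and no reduced path of length $\lambda$ lies in two distinct blocks.
\item If a reduced path of length $\lambda$ lies in a block with wall $H$, then any wall that crosses all the regions of the path is within distance $\rho'$ of $H$.
\item For every geodesic $\ell$ of length $R$, the graph $Y_\ell$ is a forest.
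\end{enumerate}
\end{definition}

\begin{theorem}\label{T:hyperbolic}
For a tight sliding system, the graph $E$ is hyperbolic.
\end{theorem}

\begin{theorem}\label{T:exists}
There is a tight sliding system over $X$ with $|\CE|>|V|$.
\end{theorem}

We first deduce the main theorem from these two results.

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $G$ is infinite, take the system from Theorem~\ref{T:exists} and choose $v_0$ in a component of negative Euler characteristic. Then $F$ is nonabelian, and $F\rtimes N$ is hyperbolic by Theorem~\ref{T:hyperbolic}. We may shrink $N$ to be torsion free and normal. If $G$ is finite, take $N=1$ and $F$ of rank two.

The subgroup $N$ is a retract of $F\rtimes N$, so it is quasiconvex. It is also malnormal. Indeed, if $1\ne a\in F$ and $1\neq g\in N\cap aNa^{-1}$, then projecting to $N$ shows that $a$ commutes with $g$, giving a copy of $\mathbb Z^2$.

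Let $F'$ be the free product of copies $F_t$ of $F$, indexed by coset representatives $t$ of $N$ in $G$. If $gt=t'n$ with $n\in N$, let $g$ map $F_t$ to $F_{t'}$ by $\phi_n$. This defines an action of $G$ on $F'$. The group $F'\rtimes N$ is an amalgam of copies of $F\rtimes N$ along $N$. An amalgam of hyperbolic groups along a malnormal quasiconvex subgroup is hyperbolic \cite{BF}. So $F'\rtimes N$ is hyperbolic, and hence so is $F'\rtimes G$.

An element outside $N$ permutes the conjugacy classes of the factors nontrivially. A nontrivial element of $N$ cannot act by an inner automorphism, since this would give a copy of $\mathbb Z^2$. Thus $G\to\Out(F')$ is injective.
\end{proof}

\section{Hyperbolicity of $E$}\label{S:hyperbolicity}

In this section we fix a tight system and prove Theorem~\ref{T:hyperbolic}. For $A,B\subset E$, write $A\preceq B$ if $A$ lies in a uniformly bounded neighborhood of $B$. Write $A\approx B$ if also $B\preceq A$. Let $[p,q]_v$ denote a geodesic from $p$ to $q$ in $\{v\}\times X$.

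\subsection{Preferred paths}
Let $\gamma$ be a path in $\CZ$ with vertices $v_0,\dots,v_k$ and regions $U_1,\dots,U_k$. For $p\in X$, set $p_0=p$ and $p_i=\pi_{U_i}(p_{i-1})$. We call $\gamma(p)=p_k$ the \emph{transport} of $p$ along $\gamma$. The \emph{lift} of $\gamma$ from $p$ is the path in $E$ made of the segments $[p_i,p_{i+1}]_{v_i}$ and the vertical edges from $(v_i,p_{i+1})$ to $(v_{i+1},p_{i+1})$, for $0\le i<k$. Thus each connection is crossed at the nearest place where it is present.

A \emph{preferred path} $\vs(x,y)$ from $x=(v,p)$ to $y=(w,q)$ is the lift from $p$ of any geodesic $\gamma$ in $\CZ$ from $v$ to $w$, followed by $[\gamma(p),q]_w$. Subpaths of preferred paths are preferred.

\begin{theorem}\label{T:slim}
For all vertices $x,y,z$ of $E$ and all choices of preferred paths, $\vs(x,y)\preceq\vs(x,z)\cup\vs(z,y)$.
\end{theorem}

Every vertex and edge of $E$ is a preferred path. So Theorem~\ref{T:hyperbolic} follows from Theorem~\ref{T:slim} and Proposition~\ref{P:guess}. The rest of this section proves Theorem~\ref{T:slim}.

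If a connection with region $U$ joins $v$ to $w$, then for all $p,q\in X$,
\begin{equation}\label{E:slide}
[p,\pi_Uq]_v\cup[\pi_Uq,q]_w\ \approx\ [p,\pi_Up]_v\cup[\pi_Up,q]_w .
\end{equation}
Indeed, by (C1) and hyperbolicity of $X$, both sides are close to the union of $[p,\pi_Up]_v$, $[\pi_Up,\pi_Uq]_v$ and $[\pi_Uq,q]_w$.

\subsection{Reversing a path}

\begin{lemma}\label{L:forget}
If $\gamma$ is a geodesic in $\CZ$ of length at least $|V|$, then transport along $\gamma$ has image of diameter less than $R$.
\end{lemma}
\begin{proof}
A wall separating two points of the image crosses every region $U_i$ of $\gamma$. So if the lemma fails, there is a geodesic of length $R$ all of whose walls cross every $U_i$. Its projections $\ell_i\subset U_i$ are geodesics crossing the same walls in the same order and direction.

For a geodesic $\ell$ of length $R$, let $T_\ell\subset\CZ$ consist of $\CV$ and the connections whose regions contain $\ell$. This is the preimage of $Y_\ell$ in $T_b$, for $b\in\ell$. By (T3), its components have at most $|V|$ vertices.

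Suppose $\ell,\ell'$ are consecutive terms as in (C3), lying in the two sides of $H$. A connection of $T_\ell$ either belongs to $T_{\ell'}$ or moves at $H$. In the second case, its ends are joined in $T_{\ell'}$ by its other version and a path in the spine. So $T_\ell$ and $T_{\ell'}$ define the same partition of $\CV$. By (C3), all the $T_{\ell_i}$ define the same partition. The vertices of $\gamma$ therefore lie in one part, which is impossible since there are more than $|V|$ of them.
\end{proof}

\begin{lemma}\label{L:reverse}
If $\vs(x,y)$ and $\vs(y,x)$ are defined by the same geodesic of $\CZ$, then $\vs(x,y)\approx\vs(y,x)$.
\end{lemma}
\begin{proof}
In the notation above, set $q_k=q$ and $q_{i-1}=\pi_{U_i}(q_i)$. By (C1), the part of $\vs(y,x)$ in $\{v_i\}\times X$ lies on a geodesic from $q_i$ to $p_i$. By symmetry it is enough to prove $[p_i,q_i]_{v_i}\preceq\vs(x,y)$.

Let $j=\min\{i+|V|,k\}$. Set $z=q$ if $j=k$, and $z=p_j$ otherwise. Transport $z$ backward from $v_j$ to $v_i$ to get a point $z'$. Either $z'=q_i$, or $d(z',q_i)<R$ by Lemma~\ref{L:forget}. Applying \eqref{E:slide} at most $|V|$ times converts the part of $\vs(x,y)$ from $(v_i,p_i)$ to $(v_j,z)$ into a path containing $[p_i,z']_{v_i}$. The claim follows.
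\end{proof}

\subsection{Single blocks}
The wall of a block plays the role of the balance point of a Euclidean triangle in \cite{DDLS}.

\begin{lemma}\label{L:block}
Let $\alpha$ be a reduced path starting at $v$ in a block with wall $H$, and suppose $\lambda\le|\alpha|\le|V|+2$. Then $d(\alpha(p),\pi_Hp)$ is uniformly bounded, and the lift of $\alpha$ from $p$ is at uniformly bounded Hausdorff distance from $[p,\pi_Hp]_v$.
\end{lemma}
\begin{proof}
Suppose a wall $W\neq H$ separates $\alpha(p)$ from $\pi_Hp$. If $W$ crossed $H$, it would cross all the regions of $\alpha$, and both points would be in the halfspace of $W$ containing $p$. So $W$ does not cross $H$. If $W$ failed to cross some region of $\alpha$, then $\alpha(p)$ would be in the same halfspace as the last such region, and hence as $H$. So $W$ crosses all the regions. Therefore $W$ separates $p$ from $H$, and it is within $\rho'$ of $H$ by (T2). Lemma~\ref{L:constants} gives $d(\alpha(p),\pi_Hp)\le c(\rho')+1$.

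The point $q=\pi_Hp$ is within distance $1$ of each region of $\alpha$. The second assertion follows by applying \eqref{E:slide} once for each edge of $\alpha$.
\end{proof}

\subsection{Ladders}

\begin{lemma}\label{L:diagram}
Every closed path in $\CZ$ bounds a disk diagram in which each face boundary maps to an immersed loop in a block and each interior arc has length less than $\lambda$. Moreover, $\CZ$ is hyperbolic.
\end{lemma}
\begin{proof}
Let $\hat\CZ$ be obtained by attaching a cone to each block. If $b,b'$ are adjacent, then each edge of $T_{b'}$ either lies in $T_b$ or is homotopic through a cone to a path in $T_b$. By induction, every edge of $\CZ$ is homotopic into the tree $T_{b_0}$, relative to its ends. So $\hat\CZ$ is simply connected.

Take a reduced van Kampen diagram in $\hat\CZ$ for the given path. Merge the triangles around each cone point into one face. Since the diagram is reduced, face boundaries are immersed, and the faces on the two sides of an interior edge map to distinct blocks. Condition (T1) now bounds the interior arcs.

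Faces have perimeter at least $20\lambda$, so Theorem~\ref{T:ladder} applies. The outer path of a shell has length more than $17\lambda$, and the rest of its boundary has length less than $3\lambda$. Removing shells one at a time gives a linear isoperimetric inequality for $\hat\CZ$. Since blocks have bounded diameter, $\CZ$ is hyperbolic.
\end{proof}

The next lemma is our version of the fan lemma of \cite{DDLS}.

\begin{lemma}[Ladder lemma]\label{L:ladder}
If $y,y'$ are equal or joined by a vertical edge, then $\vs(x,y)\approx\vs(x,y')$ for any choices of preferred paths.
\end{lemma}
\begin{proof}
Let $\gamma,\gamma'$ be the defining geodesics. By symmetry, assume $|\gamma'|\le|\gamma|$. If $y\ne y'$, extend $\gamma'$ by the connection joining $y'$ to $y$. By \eqref{E:slide}, this changes the associated path in $E$ by a bounded amount. Now $\gamma,\gamma'$ are reduced paths with the same ends. Any subpath of either has length at most $2$ more than the distance between its ends.

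Apply Lemma~\ref{L:diagram} to this bigon. Spurs occur only at the two corners, and the outer path of each shell has a corner in its interior. By Theorem~\ref{T:ladder}, the diagram is a point, a face, or a ladder running from one corner to the other. So we can write $\gamma=\alpha_1\cdots\alpha_k$ and $\gamma'=\alpha'_1\cdots\alpha'_k$, where for each $i$ one of the following holds:
\begin{itemize}
\item $\alpha_i=\alpha_i'$ is a single edge;
\item $\alpha_i$ and $\alpha'_i$, together with two \emph{rungs} of length less than $\lambda$, bound a face in a block with wall $H_i$.
\end{itemize}
A rung is either a point or an arc shared by two faces. In the second case, the lengths of $\alpha_i$ and $\alpha_i'$ sum to at least $18\lambda$ and differ by at most $2\lambda+2$. So Lemma~\ref{L:block} applies to both. Hence there is a constant $C$ with $d(\alpha_i(a),\alpha'_i(a))\le C$ for all $i$ and all $a\in X$.

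Write $x=(v,p)$. Let $a_i,a_i'$ be the transports of $p$ along the first $i$ factors of $\gamma,\gamma'$. Transports are $1$--Lipschitz. Applying Lemma~\ref{L:forget} to the last $|V|$ factors when $i>|V|$, we get $d(a_i,a'_i)\le R+C|V|$ for all $i$. The two paths in $E$ are therefore close over each common edge, and also along their final segments.

Over a face, Lemma~\ref{L:block} shows that they are close to $[a,\pi_{H_i}a]_u$ and $[a,\pi_{H_i}a]_{u'}$, where $a=a_{i-1}$ and $u,u'$ are the ends of the initial rung. If this rung is a point, we are done. Otherwise each of its regions contains a side of $H_{i-1}$ and a side of $H_i$. The point $a$ is a bounded distance from $H_{i-1}$ by Lemma~\ref{L:block}. So $[a,\pi_{H_i}a]$ stays a bounded distance from each of these convex regions. This gives $[a,\pi_{H_i}a]_u\approx[a,\pi_{H_i}a]_{u'}$.
\end{proof}

Moving $y$ horizontally changes only the last segment of $\vs(x,y)$. With Lemmas~\ref{L:reverse} and~\ref{L:ladder}, this shows that up to $\approx$ a preferred path is independent of all choices, of its orientation, and of bounded changes to its ends.

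\subsection{General triangles}

\begin{lemma}\label{L:short}
A triangle of preferred paths is uniformly slim in either of these cases:
\begin{enumerate}
\item One side lies in a bounded neighborhood of the union of the other two.
\item Two of its vertices have $\CV$--coordinates at bounded distance in $\CZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), connectedness gives a point of that side which is close to both other sides. Cut all three sides close to this point. The six resulting preferred paths form three pairs with nearby ends, so the triangle is slim.

In case (2), say that $\vs(z,y)$ has boundedly many vertical edges. Move the far end of $\vs(x,z)$ along $\vs(z,y)$. Use Lemma~\ref{L:ladder} at each vertical edge and hyperbolicity of $X$ at each horizontal segment. This gives $\vs(x,y)\preceq\vs(x,z)\cup\vs(z,y)$, and case (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:slim}]
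Since $\CZ$ is hyperbolic, there are vertices $x_1\in\vs(y,z)$, $x_2\in\vs(x,z)$ and $x_3\in\vs(x,y)$ whose $\CV$--coordinates are at bounded distance in $\CZ$. By Lemma~\ref{L:short}(2), applied twice,
\[\vs(x,x_1)\preceq\vs(x,x_3)\cup\vs(x_3,x_1)\preceq\vs(x,y)\cup\vs(y,x_1).\]
So the triangle on $x,y,x_1$ is slim by Lemma~\ref{L:short}(1). Using $x_2$, the same holds for the triangle on $x,z,x_1$. Hence
\[\vs(x,y)\preceq\vs(x,x_1)\cup\vs(x_1,y)\preceq\vs(x,z)\cup\vs(z,y).\qedhere\]
\end{proof}

\section{Signals and islands}\label{S:rules}

This section concerns only the action of $G$ on $X$. It produces the rules that will govern the two kinds of edges.

\subsection{Colors and rooms}
Choose a finite index normal subgroup $G_1<G$ such that, for all walls $H,W$ with $d(H,W)\le\rho'$:
\begin{itemize}
\item if $W\neq H$, then $W\notin G_1H$;
\item if $W$ is not near $H$, then no wall in $G_1W$ is near $H$.
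\end{itemize}
There are finitely many orbits of such pairs. Each condition asks $G_1$ to miss finitely many cosets or double cosets of wall stabilizers that do not contain $1$. So $G_1$ exists by Theorem~\ref{T:separable}. A \emph{deep subgroup} will mean a finite index normal subgroup of $G_1$.

The $G_1$--orbits of walls are called \emph{colors}, and $m$ denotes their number. Distinct walls of one color are more than $\rho'$ apart. Two colors are \emph{far} if no wall of one is near a wall of the other.

\begin{lemma}\label{L:far}
If $B$ is convex and $d(B,H)\ge\rho'$, then $B$ is separated from the wall $H$ by a wall whose color is far from that of $H$.
\end{lemma}
\begin{proof}
The first $\rho'$ walls crossed by a shortest path from $H$ to $B$ separate them, by (C2). Since $\rho'>c(\rho)$, one of these is not near $H$. Its color is far from that of $H$ by the choice of $G_1$.
\end{proof}

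The walls of color $j$ cut $X$ into convex sets, which we call \emph{$j$--rooms}. These are the vertices of a tree $\mathcal T_j$ whose edges are the walls of color $j$. Two $j$--rooms at distance at least two in $\mathcal T_j$ are more than $\rho'$ apart in $X$. Each vertex of $X$ lies in exactly $m$ rooms. The stabilizer of a wall or room in a deep subgroup acts cocompactly on it, and so is quasiconvex.

\begin{lemma}\label{L:three}
For every deep $N$ and every $L$, there is a deep $N'<N$ with the following property. Suppose $A,A',Q$ are walls or rooms with $d(A,A')\le L$. If $Q$ is near an $N'$--translate of $A$ and near an $N'$--translate of $A'$, then some $N$--translate of $Q$ is near both $A$ and $A'$.
\end{lemma}
\begin{proof}
There are finitely many $G_1$--orbits of pairs $(A,A')$, so it suffices to treat one pair. Let $S,S'$ be the stabilizers of $A,A'$ in $N$. Choose finitely many representatives $Q_a$ for the $S$--orbits of walls and rooms near $A$. Choose $Q'_b$ likewise for $A'$. Put
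\[Z_{ab}=S\,\{g\in G_1: gQ'_b=Q_a\}\,S'.\]
By Theorem~\ref{T:separable}, some deep $N'<N$ misses every $Z_{ab}$ that does not contain $1$.

If $Q$ is as in the statement, then $Q=nsQ_a=n's'Q'_b$ with $n,n'\in N'$, $s\in S$ and $s'\in S'$. So $n^{-1}n'\in Z_{ab}$, and hence $1\in Z_{ab}$. Thus $SQ_a$ and $S'Q_b'$ have a common member. It is an $N$--translate of $Q$ near both $A$ and $A'$.
\end{proof}

The next proof uses the link between double cosets and intersections of profinite closures observed by Minasyan \cite{Min23}.

\begin{lemma}\label{L:intersect}
For every deep $N$ there is a deep $N'<N$ with the following property. Let $H,H'$ be walls of color $j$. Suppose that for each color $i$ far from $j$, the $i$--rooms containing $H$ and $H'$ lie in one $N'$--orbit. Then $H'\in NH$.
\end{lemma}
\begin{proof}
First let $A,B<G_1$ be quasiconvex. There are finitely many sets of the form $(aN\cap A)(bN\cap B)^{-1}$ with $a\in A$ and $b\in B$. Choose a deep $N'<N$ missing those that do not contain $1$. If $N'a=N'b$, then the corresponding set contains $ab^{-1}\in N'$, so $aN$ meets $A\cap B$. Thus $N'A\cap N'B\subset N(A\cap B)$. Intersections of quasiconvex subgroups are quasiconvex, so by induction the analogous inclusion can be arranged for any finite family.

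It suffices to treat one wall $H$ of each color. Let $P_i<G_1$ be the stabilizers of the rooms containing $H$ that appear in the statement. By Lemma~\ref{L:far}, $\bigcap P_i$ is the stabilizer of $H$ in $G_1$. If $H'=gH$ with $g\in G_1$ satisfies the hypothesis, then $g\in\bigcap N'P_i\subset N\Stab(H)$.
\end{proof}

\subsection{Signals}
For a set $\kappa$ of walls, let $\beta_\kappa(b)\in\mathbb Z/2$ be the parity of the number of walls in $\kappa$ separating $b$ from $b_0$. If $\kappa$ is invariant under a deep subgroup $N$, then $\beta_\kappa(gb)=\beta_\kappa(b)+\beta_\kappa(gb_0)$ for $g\in N$. So $\beta_\kappa$ is invariant under a smaller deep subgroup.

Set $R_0=3m$. Choose deep subgroups $G_1>G_2>G_3>G_4>G_5$ as follows.
\begin{itemize}
\item $G_2$ is given by Lemma~\ref{L:three} for $(G_1,R_0)$.
\item $G_3$ is given by Lemma~\ref{L:three} for $(G_2,R_0)$, and preserves each part of the bipartition of every $\mathcal T_j$.
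\item $G_4$ leaves $\beta_\kappa$ invariant for every $G_3$--orbit of walls $\kappa$.
\item $G_5$ is given by Lemma~\ref{L:intersect} for $G_4$.
\end{itemize}
A \emph{probe} is a $G_3$--orbit of walls, and a \emph{switch} is a $G_5$--orbit of walls. The set of \emph{signals} is the formal disjoint union of the probes and the switches.

For a wall $H$, let $\CL(H)$ consist of all switches whose color is far from that of $H$, and all probes that contain no wall near a wall of $G_2H$. This set is nonempty by Lemma~\ref{L:far}. For $\kappa\in\CL(H)$, the function $\beta_\kappa$ is constant on the carrier of $H$. The \emph{code} of $H$ records its color, the set $\CL(H)$, and these constant values. There are finitely many codes.

A \emph{type} is a $G_3$--orbit of rooms. Distinct rooms of one type are not near each other. A type is \emph{clear of} a signal $\kappa$ if none of its rooms is near a wall of $\kappa$. An oriented geodesic \emph{enters} a room if one of its edges leads from outside the room into it.

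\begin{lemma}\label{L:signals}
Let $\sigma$ be a geodesic of length $R_0$.
\begin{enumerate}
\item Two codes of the same color with the same values on switches are equal.
\item If $\sigma$ crosses no wall belonging to a signal in $\CL(H)\cup\CL(H')$, then the colors of $H$ and $H'$ are not far.
\item Suppose $\sigma$ enters no room whose type is clear of $\kappa$, and none whose type is clear of $\kappa'$. Then $\kappa'\notin\CL(H)$ for every $H\in\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $H,H'$ be walls with these codes. Let $O,O'$ be the $i$--rooms containing them, for a far color $i$. If $O'\notin G_5O$, then a path from $H$ to $H'$ crosses the boundary of the union of the rooms in $G_5O$ an odd number of times. That boundary is a union of switches of color $i$, so the codes differ on one of them. Hence $O'\in G_5O$ for all such $i$, and $H'\in G_4H$ by Lemma~\ref{L:intersect}. The probes and their values therefore agree too.

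For the other parts, note that $\sigma$ crosses three consecutive walls $A_1,A_2,A_3$ of some color, entering rooms $O_1,O_2,O_3$. Both $d(A_1,A_2)$ and $d(O_1,O_3)$ lie between $\rho'$ and $R_0$.

(2) The probes containing $A_1$ and $A_2$ are not in $\CL(H)$. So $H$ is near a $G_2$--translate of each. By the choice of $G_2$, a wall of the same color as $H$ is near both $A_1$ and $A_2$. The same holds for $H'$. These two walls are near each other by Lemma~\ref{L:constants}(1).

(3) Let $H\in\kappa$ and $H'\in\kappa'$. Each is near a $G_3$--translate of $O_1$ and of $O_3$. So each has a $G_2$--translate near both rooms. By Lemma~\ref{L:constants}(1), $H'$ is near a wall of $G_2H$. This excludes $\kappa'$ from $\CL(H)$, whether it is a probe or a switch.
\end{proof}

\subsection{Islands}
Let $\tau_1,\dots,\tau_w$ be the types. We next construct random periodic sets of rooms which avoid one another, although a given long geodesic is likely to enter each of them. Using random choices on walls to meet periodic constraints goes back to Agol \cite{Agol}; the process here is different from his.

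\begin{proposition}\label{P:islands}
Given $\Delta\ge1$ and $\epsilon>0$, there are a deep subgroup $N$, an integer $R$, and a subsegment $\sigma(\ell)$ of length $R_0$ in each oriented geodesic $\ell$ of length $R$, with the following property. Let $\CC$ be a finite graph of valence at most $\Delta$, each of whose nodes is assigned a type. Then each node $\nu$ has a random $N$--invariant set $\Omega_\nu$ of rooms of its type such that:
\begin{enumerate}
\item If $\nu,\nu'$ are adjacent, then no room of $\Omega_\nu$ is ever near a room of $\Omega_{\nu'}$.
\item $\Omega_\nu$ is determined by independent variables attached to the nodes within distance $w$ of $\nu$.
\item If $\sigma(\ell)$ enters a room of the type of $\nu$, then $\ell$ enters a room of $\Omega_\nu$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{L:constants}(1), there is a bound $c_1$ on the number of rooms near both of two given rooms at distance at least $\rho'$. Choose $0<\eta\le\frac12$ with $(4c_1\Delta+1+w)\eta\le\epsilon$. We will choose deep subgroups $G_3=N_0>N_1>\dots>N_w$ and lengths $R_0<R_1<\dots<R_w$, independently of $\CC$.

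The sets are built in $w$ stages. At stage $i$, make the following independent choices.
\begin{itemize}
\item For each node $\nu$ of earlier type, delete each $N_i$--orbit from $\Omega_\nu$ with probability $\eta$.
\item For each node $\nu$ of type $\tau_i$, propose each $N_i$--orbit in $\tau_i$ with probability $\eta$.
\end{itemize}
A proposed orbit is placed in $\Omega_\nu$ unless a neighbor also proposed it, or it contains a room near a surviving room of a neighbor of earlier type. Properties (1) and (2) follow. At any stage, a given room belongs to $\Omega_\nu$ with probability at most $\eta$.

Call a geodesic \emph{$i$--dense} if each of its subsegments of length $R_{i-1}$ enters a room of type $\tau_i$.

\begin{claim}\label{C:dense}
Given $N_{i-1}$ and $R_{i-1}$, we can choose $N_i$ and $R_i$ so that the following holds. If $\nu$ has type $\tau_i$ and $\ell$ is $i$--dense of length $R_i$, then at the end of stage $i$, $\ell$ enters a room of $\Omega_\nu$ with probability at least $1-(4c_1\Delta+1)\eta$.
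\end{claim}

Assume the claim, and set $N=N_w$ and $R=R_w$. Given $\ell=\ell_w$, choose nested subsegments $\ell_i$ of length $R_i$ in decreasing order of $i$. If $\ell_i$ is not $i$--dense, choose $\ell_{i-1}$ to enter no room of type $\tau_i$. Otherwise choose it arbitrarily. Put $\sigma(\ell)=\ell_0$. If $\sigma(\ell)$ enters a room of type $\tau_i$, then $\ell_i$ is $i$--dense and the claim applies. The room it provides is deleted at a later stage with probability at most $w\eta$. This proves (3).
\end{proof}

\begin{proof}[Proof of Claim~\ref{C:dense}]
Let $j$ be the color of $\tau_i$. Apply Lemma~\ref{L:three} to $(N_{i-1},2R_{i-1})$ to get $N'$. Shrink $N'$ so that distinct walls at distance at most $R_{i-1}$ lie in distinct $N'$--orbits. Let $K\lhd G_1$ be generated by the stabilizers in $N'$ of all $j$--rooms. Since $N'$ acts on $\mathcal T_j$ without inversions, $\mathcal T_j/K$ is a tree and $N'/K$ is free. By cocompactness of the stabilizers, the rooms near any one $j$--room fall into at most $D_1$ orbits under $K$, for some constant $D_1$.

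Choose $q$ with $(1-\eta^{1+\Delta+D_1\Delta})^{q/2}\le\eta$, and put $R_i=(q+4)R_{i-1}$. Let $O_0,O_1,\dots$ be the $j$--rooms visited by an $i$--dense geodesic $\ell$ of length $R_i$. Consecutive walls of color $j$ along $\ell$ are at most $R_{i-1}$ apart. Hence $d(O_t,O_{t+2})\le2R_{i-1}$, and these rooms project to a geodesic in $\mathcal T_j/K$.

The rooms near some $O_t$ form finitely many $K$--orbits. Choose a deep $N_i$ with $K<N_i<N'$ that keeps these orbits distinct. This is possible because room stabilizers are finitely generated, and finitely generated subgroups of the virtually free group $G_1/K$ are separable by M.~Hall's theorem. There are finitely many $G_1$--orbits of $\ell$, so one $N_i$ works for all of them.

Choose $q$ indices $t$ for which $O_t$ has type $\tau_i$ and $O_{t\pm2}$ are defined. They differ pairwise by at least two. Let $\mathcal Q_t$ be the set of rooms near both $O_t$ and one of $O_{t\pm2}$, so that $|\mathcal Q_t|\le2c_1$. Call $t$ \emph{free} if, before stage $i$, no neighbor of $\nu$ holds a room of $\mathcal Q_t$. Each index fails to be free with probability at most $2c_1\Delta\eta$. By Markov's inequality, at least $q/2$ indices are free with probability at least $1-4c_1\Delta\eta$. Condition on such an outcome of the earlier stages.

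Let $t$ be free, and let $Q$ be a room near $O_t$ held by a neighbor. We assert that no $N_i$--translate of $Q$ is near $O_{t'}$ for another chosen index $t'$. Otherwise some $K$--translate would be, by the choice of $N_i$. The $j$--rooms near $Q$ span a subtree of $\mathcal T_j$. Its image in $\mathcal T_j/K$ would contain the images of $O_t$ and $O_{t'}$, and hence the image of $O_{t-2}$ or $O_{t+2}$. By Lemma~\ref{L:three}, an $N_{i-1}$--translate of $Q$ would then lie in $\mathcal Q_t$. The sets from earlier stages are $N_{i-1}$--invariant, so this contradicts freeness.

For free $t$, consider the event that $\nu$ proposes $N_iO_t$, that no neighbor proposes it, and that every room near $O_t$ held by a neighbor is deleted. This has probability at least $\eta^{1+\Delta+D_1\Delta}$, and it implies $O_t\in\Omega_\nu$. The orbits $N_iO_t$ are distinct. So by the previous paragraph, these events involve disjoint sets of choices. All of them fail with probability at most $\eta$.
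\end{proof}

\section{Construction of a tight system}\label{S:construction}

We now prove Theorem~\ref{T:exists}. Let $k$ be the number of signals and $s$ the number of codes. Set
\[L=2ks(2k+1),\qquad\lambda=L+8k+10,\qquad r=10\lambda,\qquad D=2kms(rk+1).\]

\subsection{Modules}

\begin{lemma}\label{L:chords}
There is a graph of girth at least $20\lambda$ that is the edge-disjoint union of a path $x_1,\dots,x_{n_0}$ and $D+1$ perfect matchings of its vertices.
\end{lemma}
\begin{proof}
Start with two vertices joined by $D+3$ edges. This is a Hamiltonian cycle together with $D+1$ perfect matchings. Give the edges distinct powers of $2$ as weights, and take the associated $\mathbb Z/p$--cover for a large prime $p$. Every embedded cycle has nonzero signed weight. So the girth increases, and the Hamiltonian cycle lifts to a Hamiltonian cycle. Repeat this, and finally delete one edge of the cycle.
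\end{proof}

The edges of the matchings are called \emph{chords}. Order the ends of each chord. The chords in the first matching are \emph{public}, and the others are \emph{private}. Chords will serve as attaching sites, and will not be edges of $Y_b$.

A \emph{strand} from a vertex $a$ to a vertex $a'$ is specified by a code and a number of \emph{rounds}. In each round, list every signal of the code once. This gives a sequence $\kappa_1,\dots,\kappa_{n-1}$, and we put $\kappa_n=\kappa_1$. Set $u_0=a$ and $u_n=a'$, and introduce new \emph{middle vertices} $u_1,\dots,u_{n-1}$. The strand consists of $n$ \emph{contacts}. The $i$th contact has label $\kappa_i$ and consists of two edges:
\begin{itemize}
\item a \emph{random edge} with tail $u_{i-1}$;
\item an edge with tail $u_i$, which is a \emph{signal edge} if $i<n$ and a random edge if $i=n$.
\end{itemize}
The two edges of a contact will be given a common \emph{home} vertex. When all heads are at home, the strand is a path of length $2n$ from $a$ to $a'$. The tail of a signal edge meets exactly one other edge, and that edge is random.

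For each signal $\kappa$, define a \emph{module} as follows. It has vertices $x_1,\dots,x_{n_0}$, called \emph{stations}.
\begin{itemize}
\item For $i<n_0$ not divisible by $L$, there is a random edge with tail $x_{i+1}$ and home $x_i$, called a \emph{gap edge}.
\item For $i<n_0$ divisible by $L$, there is a \emph{public valve} from $x_i$ to $x_{i+1}$. It consists of one strand with two rounds for each code of a wall in $\kappa$.
\item For each station $y$ and color $j$, there is a new vertex $y_j$ and a \emph{private valve} from $y$ to $y_j$. It consists of one strand with $r$ rounds for each code of color $j$.
\end{itemize}
The gap edges and public valves form the \emph{track} of the module.

\subsection{Assembling the modules}
Take one module for each signal. Their public valves have at most $k(n_0/L)s(2k+1)=n_0/2$ contacts in total. Their private valves have at most $kn_0ms(rk+1)=Dn_0/2$. So we can assign to each contact its own chord in the module of its label, public or private according to its valve. This defines a finite directed graph $\CG_0$ whose vertices are the modules. It has an edge for each contact, leading from the module that \emph{owns} the contact to the module that \emph{hosts} it.

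Let $\CG$ be a finite cover of $\CG_0$ of girth at least three, to be specified later. Girth and distance in $\CG$ ignore directions. Place a copy of the appropriate module at each vertex, and lift the assignment of chords. If a contact is assigned the chord $(y,y')$, then $y$ is the home of both of its edges. Let $V$ and $\CE$ consist of all vertices and edges of these modules. Each edge is owned by the module containing its tail. Each strand has at least three more edges than middle vertices, and each station has $m$ private valves. Therefore $|\CE|>|V|$.

For a signal edge $e$ with label $\kappa$ and chord $(y,y')$, define
\[h_e(b)=\begin{cases}y&\text{if $\beta_\kappa(b)$ is the value recorded in the code of its strand,}\\ y'&\text{otherwise.}\end{cases}\]

For a random edge in the track of a module with signal $\kappa$, the \emph{allowed} types are those clear of $\kappa$. For a random edge in a private valve, all types are allowed. Let $\CC$ have a node $(e,\tau)$ of type $\tau$ for each random edge $e$ and allowed type $\tau$. Join two distinct nodes if their owners are at distance at most two in $\CG$. The valence of $\CC$ has a bound $\Delta$ independent of $\CG$.

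Let $C$ bound the number of edges in a module. Let $B$ bound the number of vertices in a ball of radius $4w+6$ in any cover of $\CG_0$. Apply Proposition~\ref{P:islands} with $\Delta$ and $\epsilon=1/(2BC)$. The resulting $N$ and $R$ are independent of $\CG$. Shrink $N$ so that it lies in $G_5$ and leaves $\beta_\kappa$ invariant for every signal $\kappa$.

The \emph{islands} of a random edge $e$ are the rooms in $\bigcup_\tau\Omega_{(e,\tau)}$. No two of them are near each other. If $e$ has home $y$, define
\[h_e(b)=\begin{cases}y_j&\text{if $b$ lies in an island of $e$ that is a $j$--room,}\\ y&\text{if $b$ lies in no island of $e$.}\end{cases}\]

\subsection{Moves and blocks}

\begin{proposition}\label{P:system}
For every choice of $\CG$ and every outcome of the random process, these data define a sliding system satisfying \textup{(T1)} and \textup{(T2)}.
\end{proposition}
\begin{proof}
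The head of a signal edge changes exactly across the walls of its label. The head of a random edge changes exactly across the walls bounding its islands. In both cases it is constant on each side of such a wall. We now specify the moves at a wall $H$. Note that all signal edges on a strand with the code of $H$ are at home on the carrier of $H$.

Suppose a random edge $e$ with home $y$ moves at $H$, and $H$ has color $j$. Take $M=\{e\}$. Let $S$ be the strand with the code of $H$ in the private valve from $y$ to $y_j$. The islands of the random edges of $S$ are not near those of $e$, so these edges are at home on the carrier of $H$. For the same reason, no other random edge with home $y$ moves at $H$.

Suppose a module has signal $\kappa\ni H$. Let $M$ be the set of signal edges that it hosts, if there are any. Let $S$ consist of its gap edges and, from each public valve, the strand with the code of $H$. The random edges of $S$ are at home on the carrier of $H$, because their allowed types are clear of $\kappa$.

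Since $\CG$ has no loops or multiple edges, in both cases $S$ is an embedded path and the tails of $M$ are distinct and not on $S$. So we have a sliding system. A block of the first kind is a cycle of length at least $2r=20\lambda$. A block of the second kind is a subdivision of a subgraph of the graph in Lemma~\ref{L:chords}. This proves the girth bound.

Let $\alpha$ be a reduced path of length $\lambda$ in a block with wall $H$. We assert:
\begin{equation}\label{E:pin}
\text{if $d(W,H)\ge\rho'$, then some region of $\alpha$ misses the carrier of $W$.}
\end{equation}
If $\alpha$ contains both versions of a moving edge, this holds because their regions lie in opposite halfspaces of $H$. Otherwise $\alpha$ contains a subpath of the spine of length $\lambda-2$. A round has length at most $2k$, and a public strand has length at most $4k+2$. So $\alpha$ contains a full round, and thus a signal edge for each switch in $\CL(H)$. By Lemma~\ref{L:far}, a wall in one of these switches separates $W$ from $H$. The region of the corresponding connection contains the carrier of $H$ and is not crossed by this wall. This proves \eqref{E:pin}, and hence (T2).

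Finally, suppose $\alpha$ lies in two distinct blocks, coming from moves $(M,S)$ at $H$ and $(M',S')$ at $H'$. Suppose first that $S,S'$ lie in the same private valve or the same track. Then $H,H'$ have the same color. If $H=H'$, the two moves coincide and the blocks are disjoint. If $H\ne H'$, then \eqref{E:pin} with $W=H'$ is a contradiction.

In all other cases $S$ and $S'$ share no element of $\CE$. Each of $M\cap M'$, $M\cap S'$ and $M'\cap S$ has at most one element. This is because a move of the first kind has one moving edge, a signal edge has one host, and at most one contact joins two modules. The embedded path $\alpha$ uses each element of $\CE$ at most twice. So $\lambda\le6$, a contradiction. This proves (T1).
\end{proof}

\subsection{Long cycles}
It remains to arrange (T3). We first use the random edges to bound the components of $Y_\ell$. Counting well separated bad sites in this way is a device of Beck \cite{Beck}.

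\begin{lemma}\label{L:long}
There is $r_0$, independent of $\CG$, for which some outcome of the random process has the following property. For every geodesic $\ell$ of length $R$, each component of $Y_\ell$ lies in the modules of a ball of radius $r_0$ in $\CG$.
\end{lemma}
\begin{proof}
It suffices to consider $T$ oriented geodesics $\ell$ representing the $N$--orbits, where $T$ is independent of $\CG$. Fix one of them. Call a random edge \emph{exposed} if $\sigma(\ell)$ enters a room of a type allowed for it. Every random edge in a private valve is exposed. In a track, either all random edges are exposed or none are. In the second case call the track \emph{sheltered}.

Delete the exposed edges from $Y_\ell$. Each remaining edge outside the sheltered tracks is a signal edge whose tail now has valence one. Edges of different sheltered tracks have no common vertex. Indeed, by Lemma~\ref{L:signals}(3), a contact of one is never hosted by the module of another, and the public chords in any third module are disjoint. So each remaining component lies in modules within distance two of a single module.

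Call a module \emph{bad} if it owns an exposed edge of $Y_\ell$. By Proposition~\ref{P:islands}, this has probability at most $C\epsilon=1/(2B)$. It depends only on variables attached to modules within distance $2w$. A \emph{chain} is a sequence of $n$ modules that are pairwise more than $4w$ apart, with consecutive ones at most $4w+6$ apart. All modules of a given chain are bad for a given $\ell$ with probability at most $(2B)^{-n}$. Each such event shares variables with at most $Tn^2B^n$ such events. Choose $n$ with $3Tn^22^{-n}\le1$. By the local lemma, there is an outcome in which none of these events occurs.

Set $r_0=(n+2)(4w+6)$, and suppose a path in $Y_\ell$ joins modules more than $r_0$ apart. The owners of its exposed edges form a sequence of bad modules. Consecutive terms are at most $6$ apart, and the first and last are more than $n(4w+6)$ apart. Start at the first term. Repeatedly pass to the term following the last one within distance $4w$ of the current term. This produces a chain of bad modules, a contradiction.
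\end{proof}

\subsection{Short cycles}
The signal edges now remove the remaining cycles. No probability is involved.

\begin{lemma}\label{L:nocycle}
Let $\ell$ be a geodesic of length $R$. No embedded cycle of $Y_\ell$ lies in a set of modules that spans a tree in $\CG$.
\end{lemma}
\begin{proof}
Suppose $\xi$ is such a cycle. The two edges of a contact are the only edges joining the two sides of the corresponding edge of the tree. So $\xi$ uses both or neither. Middle vertices have valence two. Hence, if $\xi$ uses an edge of a strand, it uses the whole strand, and $\ell$ crosses no wall belonging to a signal of its code. Call a signal edge of $\xi$ \emph{away} if its head along $\ell$ is not its home.

We first show that no signal edge of $\xi$ labeled by a switch is away. Suppose $e$ is such an edge, with chord $(y,y')$ in the module $Q$. We make two observations.

\emph{The owner of $e$ owns a second such edge.} The strand of $e$ has at least two rounds. So it has another signal edge with the same label and recorded value.

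\emph{The host $Q$ hosts a second such edge.} The color of the switch of $Q$ is far from the color of the code of the strand of $e$. By Lemma~\ref{L:signals}(2), $\xi$ therefore uses no public strand of $Q$. Suppose all other signal edges of $\xi$ hosted by $Q$ are at home. Remove from $\xi$ the contact of $e$ and everything on its owner's side of the tree. What remains is a path from $y'$ to either $y$ or some $y_j$. Assign a station of $Q$ to each vertex of this path, as follows. The station $x$ is assigned to itself, to the vertices of its private valves, and to all vertices beyond a contact that belongs to one of those valves or has home $x$. Along the path, the assigned station changes only at gap edges of $Q$. But the chord $(y,y')$ spans at least $20\lambda-1\ge L$ steps of the track, so a public valve lies between $y$ and $y'$. This is a contradiction.

Alternating the two observations gives an infinite path without backtracking in a finite tree. So there is no such edge $e$.

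It follows that the code of each strand in $\xi$ records the values that its switches actually take on $\ell$. By Lemma~\ref{L:signals}(1), $\xi$ uses at most one strand from each valve.

The modules and contacts used by $\xi$ form a finite directed tree. Choose one of these modules, $P$, that hosts none of these contacts. For each contact of $P$ used by $\xi$, collapse to a point the arc of $\xi$ joining its two heads on the host's side. We obtain an embedded cycle made of gap edges of $P$ and at most one strand from each valve of $P$. But these edges form a forest, since collapsing each private strand to its station leaves a subgraph of a path. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exists}]
Free groups are residually finite, so $\CG_0$ has a finite cover $\CG$ of girth greater than $2r_0+1$. Balls of radius $r_0$ in $\CG$ span trees. Take the outcome given by Lemma~\ref{L:long}. By Lemma~\ref{L:nocycle}, every $Y_\ell$ with $\ell$ of length $R$ is a forest, which is (T3). Proposition~\ref{P:system} gives (T1) and (T2).
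\end{proof}

\appendix
\section{Notation index}\label{S:notation}
\begin{itemize}
\item $X$, $\pi_U$, $\rho$, $\rho'$, carriers, sides, nearness: \S\ref{S:background}.
\item $V$, $\CE$, $h_e$, $Y_b$, $Y_\ell$, moves, spines, regions: \S\ref{S:setup}.
\item $\CV$, $T_b$, $E$, $\CZ$, connections, blocks, (T1)--(T3): \S\ref{S:setup}.
\item $\gamma(p)$, $\vs(x,y)$, $[p,q]_v$, $\preceq$, $\approx$: \S\ref{S:hyperbolicity}.
\item $G_1,\dots,G_5$, colors, rooms, signals, $\beta_\kappa$, $\CL(H)$, codes, types, $\sigma(\ell)$: \S\ref{S:rules}.
\item $\CG$, chords, strands, contacts, modules, valves, tracks, islands: \S\ref{S:construction}.
\end{itemize}

\end{document}
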